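# Igusa's conjecture on exponential sums at all primes, including the primes of bad reduction

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the exponential sums modulo $p^m$, $m\ge2$, of an integer polynomial decay with exponent the motivic oscillation index, with one constant for all primes. The same exponent holds over every $p$-adic field, whatever the reduction of the polynomial. We deduce the Cluckers–Nguyen conjecture for all moduli, with a constant that depends only on the leading form.

## 1 Introduction

### 1.1

Let $f\in\mathbb Z[x_1,\dots,x_n]$ be non-constant. For a primitive $N$-th root of unity $\omega$, put
$$E_f(N,\omega)=N^{-n}\sum_{x\in(\mathbb Z/N\mathbb Z)^n}\omega^{f(x)}.$$
Let $K$ be a $p$-adic field, with valuation ring $\mathcal O$, uniformizer $\pi$ and residue field $\mathbb F_q$. For a non-trivial additive character $\psi$, let $m_\psi$ be the least $m$ with $\psi(\pi^m\mathcal O)=1$. For a Schwartz–Bruhat function $\Phi$, put
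$$E^\Phi_{f,K,\psi}=\int_{K^n}\Phi(x)\psi(f(x))\,|dx|,$$
and omit $\Phi$ when it is the characteristic function of $\mathcal O^n$.

The *motivic oscillation index* $\operatorname{moi}(f)$ is the supremum of the $\sigma$ for which $E_{f,K,\psi}=O_K(q^{-\sigma m_\psi})$ holds for every $K$ of sufficiently large residue characteristic. By Igusa's asymptotic expansion, this is the index defined through poles of zeta functions in [CMN19]. By definition, no larger exponent can hold for all $K$.

**Conjecture 1.1** (Igusa [Igu78], in the form of [CV16, CMN19]). *For $\sigma<\operatorname{moi}(f)$, the bound $|E_{f,K,\psi}|\le Cq^{-\sigma m_\psi}$ holds with one constant $C$ for all $K$ of large residue characteristic and all $m_\psi\ge2$.*

Let $d$ be the degree of $f$, let $f_d$ be its leading form, and let $s$ be the dimension of the critical locus of $f_d$.

**Conjecture 1.2** (Cluckers–Nguyen [CN24]). *If $d>1$, then $E_f(N,\omega)=O_{f,\varepsilon}(N^{-(n-s)/d+\varepsilon})$.*

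### 1.2

Let $a(f)\le 1$ be the least log-canonical threshold of the polynomials $f-b$, $b\in\mathbb C$. Theorem 3.1.3 of Nguyen's thesis [Ngu19], obtained with Chambille, gives the exponent $\min\{a(f),1/2\}$. Cluckers, Mustață and Nguyen [CMN19] reached $a(f)$, which is optimal for non-rational singularities. Other known cases include non-degenerate polynomials [Ngu19, Ch. 2], three variables [NV22], and certain weighted homogeneous isolated singularities [NY26].

For Conjecture 1.2, Nguyen [Ngu21] proved the exponent $(n-s)/2(d-1)$. The survey [Clu26] lists the conjecture as open even for powers of a fixed prime, and even for $s=0$. Note that $\operatorname{moi}(f)$ is defined by large primes only, so Conjecture 1.1 does not control the primes of bad reduction. Our results do.

**Main Theorem 1.3.** *Let $\sigma\le\operatorname{moi}(f)$ be a positive real number.*

1. *There is a constant $C$ such that, for **all** primes $p$, all $m\ge2$ and all $\omega$,*
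$$|E_f(p^m,\omega)|\le Cm^{n-1}p^{-\sigma m}.$$
*Likewise $|E_{f,K,\psi}|\le Cm_\psi^{n-1}q^{-\sigma m_\psi}$ for all $K$ of large residue characteristic and $m_\psi\ge2$.*
2. *For **every** $p$-adic field $K$ and every $\Phi$, we have $|E^\Phi_{f,K,\psi}|\le C_{K,\Phi}\,m_\psi^{n-1}q^{-\sigma m_\psi}$ for all $m_\psi\ge1$.*

**Main Theorem 1.4.** *If $d>1$, then $\operatorname{moi}(f)\ge(n-s)/d$. Moreover, for every $\varepsilon>0$ there is a constant $c$, depending only on $f_d$ and $\varepsilon$, such that*
$$|E_f(N,\omega)|\le cN^{-(n-s)/d+\varepsilon}\qquad\text{for all }N\ge1\text{ and all }\omega.$$

**Remark 1.5.** The consequences drawn from Conjecture 1.2 in [CN24] become unconditional. The singular series converges absolutely if $n-s>2d$, and the strong monodromy conjecture holds at every prime for poles with real part greater than $-(n-s)/d$. We do not prove the expected equality of $\operatorname{moi}(f)$ with the minimal exponent, and we do not remove $\varepsilon$.

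### 1.3

In Section 2 we single out the *essential* divisors of a log resolution, by a condition on complex jet schemes. In Section 3 we show that only these divisors contribute to the cohomology of jets over a local field. To do so we let a point of characteristic zero collide with the point $\pi=0$. In Section 4 we use Smith theory to obtain exact bounds at large primes. Section 5 proves the main theorems.

Several ideas are borrowed. The stratification of contact loci comes from [DL99, BFLN22], and its use in Section 3 is modelled on finite generation in symplectic cohomology [GP20]. Colliding points are the Beilinson–Drinfeld fusion, in the mixed characteristic form of [FS21]. A family of rings linking equal and mixed characteristic was used for affine Grassmannians by Bando [Ban]. Lemma 4.2 is Steenrod's power construction combined with Smith localization, as in [Sei15]. The moment argument in 5.4 is in the style of Mordell.

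## 2 Jet spaces and essential divisors

### 2.1 Cohomology of cylinders

Let $K$ be a non-archimedean local field of any characteristic, and put $k=\overline{\mathbb F}_q$. Let $X$ be a principal open subscheme of $\mathbb A^n_{\mathcal O}$, and let $f$ be a non-constant polynomial over $\mathcal O$. Write $W(R)$ for the $\mathcal O$-Witt vectors of a perfect ring $R$; in equal characteristic, $W(R)=R[[\pi]]$. The *arcs* of $X$ are the points of $X(W(R))$. Their truncations modulo $\pi^L$ form a perfect $k$-scheme of dimension $nL$. We use the same language for arcs $X(R[[t]])$ over an algebraically closed field.

For a cylinder $S$ and a complex $\mathcal F$, both defined at level $L$, put
$$\mathbb H^\kappa(S,\mathcal F)=H_c^{2nL-\kappa}(S_L,\mathcal F).$$
This does not depend on $L$. Unless stated otherwise, the coefficients are a finite field $\Lambda$ of characteristic $\ell\ne p$ containing the $p$-th roots of unity. We omit Tate twists in geometric statements.

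The $\overline{\mathbb Q}_\ell$-Betti numbers are at most the mod $\ell$ ones. Normalize Frobenius by $q^{-nL}$. If $\mathcal F$ has weights $\le0$, its eigenvalues on $\mathbb H^\kappa$ then have modulus at most $q^{-\kappa/2}$ [Del80].

Let $Z_m=\{\operatorname{ord}f\ge m\}$, and let $f_m=f/\pi^m\bmod\pi$ on $Z_m$. The codimension of $Z_m$ tends to infinity with $m$. For a complex $\mathcal K$ on $\mathbb A^1$, write $\mathcal K_m=f_m^*\mathcal K$.

We use two such complexes: an Artin–Schreier sheaf $\mathcal A$, and the fibre $\mathcal N$ of the Gysin map $\Lambda_0\to\Lambda(1)[2]$. Both have weights $\le0$ and zero cohomology with compact support. The complex $\mathcal N$ is invariant under scaling, and the trace of Frobenius on $\mathbb H^*(Z_m,\mathcal N_m)$ is
$$\Delta(m)=\operatorname{vol}(Z_{m+1})-q^{-1}\operatorname{vol}(Z_m).$$
In characteristic $p$ we have
$$\mathcal N=R\mathrm{pr}_{2!}\,\mathcal A(zy)(1)[2],\qquad (z,y)\in\mathbb G_m\times\mathbb A^1.\tag{2.1}$$

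### 2.2 Essential divisors

A *log resolution* $Y\to X$ of $f$ will be a composition of blow-ups with smooth centres over $f=0$, such that $\operatorname{div}f=\sum_{i\in I}N_iE_i$ has simple normal crossings. Write $K_{Y/X}=\sum(\nu_i-1)E_i$.

Work over an algebraically closed field. Let $\mathrm{Cont}_{i,r}$ be the closure of the set of arcs whose lift meets $E_i$ with order $r\ge1$ and misses the other components. It is an irreducible cylinder of codimension $r\nu_i$ in $Z_{rN_i}$ [DL99]. The map $\mathcal N\to\Lambda_0$, followed by restriction, gives a linear form
$$\theta_{i,r}:\mathbb H^{2r\nu_i}(Z_{rN_i-1},\mathcal N_{rN_i-1})\to\mathbb H^{2r\nu_i}(Z_{rN_i},\Lambda)\to\mathbb H^{2r\nu_i}(\mathrm{Cont}_{i,r},\Lambda)=\Lambda.$$

**Definition 2.1.** The divisor $E_i$ is *inessential* if $\theta_{i,r}=0$ for some $r$, and *essential* otherwise.

For $f\in\mathbb Z[x]$ and each critical value $b$, fix a log resolution of $f-b$ over $\mathbb Q(b)$. Let $\sigma(f)$ be the least ratio $\nu_i/N_i$ among the geometric components, for all $b$, that are essential for rational Betti cohomology. If there is none, put $\sigma(f)=\infty$.

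**Lemma 2.2.** *For almost all $\ell$, every component with $\nu_i/N_i<\sigma(f)$ is inessential mod $\ell$, both in characteristic zero and in all sufficiently large characteristics. If $E_i$ is essential and $r,\ell$ are fixed, then $\theta_{i,r}\ne0$ with $\mathbb Q_\ell$-coefficients in all sufficiently large characteristics.*

*Proof.* Only finitely many forms on finitely generated integral cohomology groups are involved. Exclude the $\ell$ that divide their torsion. Then use comparison with étale cohomology, and constructibility and base change for direct images with compact support over a ring of integers. ∎

## 3 A vanishing theorem over all local fields

We consider two cases.

- **(M)** $K$ is $p$-adic, and $\mathcal K=\mathcal N$.
- **(E)** $K=\mathbb F_q((\pi))$; the scheme $X$, the polynomial $f$ and the resolution are defined over $\mathbb F_q$; and $\mathcal K=\mathcal A$.

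In case (M) the resolution is given over $K$, and nothing is assumed about its reduction.

**Proposition 3.1.** *Let $\sigma>0$. Suppose that every component with $\nu_i<\sigma N_i$ is inessential over $\overline K$, with coefficients in $\Lambda$. Then there is $C$ such that, for all $m\ge1$,*
$$\mathbb H^\kappa(Z_m,\mathcal K_m)=0\ \text{ for }\kappa<2\sigma m-C,\qquad\dim\mathbb H^*(Z_m,\mathcal K_m)\le Cm^C.$$

An unramified extension of $K$ does not change these groups. So we may assume that each $E_i$ stays irreducible over $W(k)[1/\pi]$.

### 3.1 A stratification of the arcs

Choose an effective divisor $A$, supported on $\bigcup E_i$, with $-A$ sufficiently ample. Put $J=\{0,*\}\sqcup I$, ordered with $0$ first. Choose polynomials $\varphi_{j\beta}$, for $j\in J$ and $0\le\beta<e$, with coefficients in $\mathcal O$ (in $\mathbb F_q$ in case (E)), such that:

- $\varphi_{0\beta}=f$;
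- the $\varphi_{*\beta}$ generate $\mathcal O_Y(-A)$ and embed $Y$ in $X_K\times\mathbb P^{e-1}$;
- the $\varphi_{i\beta}$ generate $\mathcal O_Y(-A-E_i)$.

For a multi-index $\alpha=(\alpha_j)$, let $Y_\alpha$ be the open set where each $\varphi_{j\alpha_j}$ is a generator. Its ring is $B_\alpha[1/\pi]$, where $B_\alpha=\mathcal O(X)[\varphi_{j\beta}/\varphi_{j\alpha_j}]$.

By ampleness, we can take the non-vanishing loci of the sections $\varphi_{*\beta}$ so small that every chart is standard étale:
$$\mathcal O(Y_\alpha)=K[\eta_1,\dots,\eta_n,u,1/g]/(G),\qquad\partial_uG\text{ invertible}.$$
We also arrange that each $E_i$ meeting $Y_\alpha$ is cut out by one of the coordinates, which we call $\eta_i$. After rescaling, $\eta$ and $u$ lie in $B_\alpha$, and $G,g$ have coefficients in $\mathcal O$.

For an arc $x$, define the vector $w(x)$ by
$$w(x)_j=\min_\beta\bigl(\operatorname{ord}\varphi_{j\beta}(x)+\beta/e\bigr).$$
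Thus $w(x)_0=\operatorname{ord}f(x)$, and the fractional parts of $w(x)$ select a chart $\alpha$. Let $S_w=\{w(x)=w\}$, and let $F_w=\{w(x)\ge w\}$ for the lexicographic order. Then $F_w$ is closed, and $F_w\setminus S_w$ is again of the form $F_{w'}$. For fixed $w_0$, only finitely many $S_w$ are non-empty, since each ideal $(\varphi_{j\beta})_\beta$ contains a power of $\pi f$.

Let $\mathbf n_i\in\mathbb N^J$ be the vector of multiplicities of these ideals along $E_i$, and put $k_i(w)=\lfloor w_i\rfloor-\lfloor w_*\rfloor$. A unit on $Y_\alpha$ has bounded order on the points of $B_\alpha$. Hence, whenever $S_w\ne\emptyset$,
$$w=\sum_i k_i(w)\,\mathbf n_i+O(1),\qquad k_i(w)\ge-O(1).\tag{3.1}$$

### 3.2 Two families of rings

We use the functor $R\phi_!$ for diamonds [Sch17]. We need its base change theorem, projection formula, Künneth formula and excision triangle. We also need the identity $\phi^!=\phi^*[2]$ for an affine line, and the agreement of $R\phi_!$ with the algebraic functor on schemes of finite type [Sch17, §§22, 24, 27].

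Let $\Omega\supset k$ be a complete algebraically closed non-archimedean field, with pseudo-uniformizer $\varpi$. Let $\mathbb D$ be the perfectoid closed unit disc over $\Omega$, with coordinate $z$. For an affinoid perfectoid $\operatorname{Spa}(R,R^+)$ over $\mathbb D$, we define a ring $\mathcal R$ and an element $\xi\in\mathcal R$ in two ways.

**Family I.** Put $a=\varpi z$ and $\xi=\pi-[a]$. Let $\mathcal R$ be the $\pi\xi$-adic completion of $W(R^+)[1/[\varpi]]$; see [FS21, §§II.1, VI.1]. Then $\mathcal R/\pi^M=W(R)/\pi^M$. Over $z=0$ we have $\xi=\pi$ and $\mathcal R=W(R)$. Over $z\neq0$ we have $\mathcal R=W(R)\times B^+_{\rm dR}$, where $B^+_{\rm dR}$ is the completion along $\xi$.

**Family II.** Fix $a\in\Omega$ with $0<|a|<1$, and the corresponding ring $B^+_{\rm dR}$. Let $\xi$ be a variable, and let $\mathcal R$ be the $\xi$-adic completion of
$$B^+_{\rm dR}[\xi]/(\pi-[a]-[z]\xi).$$
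Here $\pi$ is invertible. Over $z=1$ we recover $B^+_{\rm dR}$. Over $z=0$ we get the power series ring $R^\sharp[[\xi]]$ over the untilt $R^\sharp$.

In both families, $\pi$ and $\xi$ are non-zero-divisors, $\mathcal R$ is $\pi\xi$-adically complete, and $\mathcal R/\xi$ is an untilt of $R$. A *monomial* is a product of powers of $\pi$ and $\xi$. The quotient of $\mathcal R$ by a monomial is an iterated extension of affine lines over untilts. It is therefore a finite-dimensional, partially proper, locally spatial diamond. Divisibility by a monomial is a closed condition, and invertibility is an open one.

Subsets of $X(\mathcal R)$ are always viewed at a sufficiently high level $X(\mathcal R/(\pi\xi)^L)$.

Call a morphism a *cell* if it is a finite composition of torsors under $\mathcal R$-modules of the following kind. Locally in the v-topology, the module is the cokernel of a square matrix $P$ whose determinant is a unit times a given monomial.

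**Lemma 3.2.** *For a cell $\phi$ there is a canonical isomorphism between $R\phi_!\Lambda$ and a shift of $\Lambda$.*

*Proof.* We treat one torsor, by induction on the degree of the monomial. Let $\tau\in\{\pi,\xi\}$ be its first non-invertible factor. The invertible $\mathcal R/\tau$-modules that are quotients of $\operatorname{coker}P$ form a closed subspace $\mathbb P'$ of a projective space over the base. The geometric fibres of $\mathbb P'$ are non-empty projective spaces.

Over $\mathbb P'$, our torsor maps to a torsor under the universal line bundle. The fibres of this map are torsors under the kernel, which is locally the cokernel of a matrix with determinant $\det P/\tau$. Induction and the trace map of the affine line give the isomorphism over $\mathbb P'$. It descends, because $\mathbb P'$ is proper and surjective over the base, with connected fibres. The construction does not depend on the presentation $P$, so it also descends in the v-topology. ∎

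For a chart $\alpha$ and $w,v\in\mathbb N^J$, let $U=U(\alpha,w,v)\subset X(\mathcal R)$ be the locus where all quotients
$$\varphi_{j\beta}(x)/\pi^{w_j}\xi^{v_j}\tag{3.2}$$
lie in $\mathcal R$, and are units for $\beta=\alpha_j$. In Family I, the fibre of $U$ over $z\ne0$ is a product $U^\pi\times U^\xi$.

**Lemma 3.3.** *There is a constant $M_0$ with the following properties.*

1. *If $E_i$ misses $Y_\alpha$ or is not geometrically irreducible, then every stratum $S_w$ in the chart $\alpha$ with $k_i(w)\ge M_0$ is empty.*
2. *In Family I, let $E_i$ be geometrically irreducible and meet $Y_\alpha$. Let $v=r\mathbf n_i$ and $k_i(w)\ge M_0$. Then $U$ is a finite disjoint union of open pieces, each with maps*
$$U\to\widetilde T\to T\times\mathbb D,$$
*where $T$ is a perfect $k$-scheme on which the quotients (3.2) modulo $\pi$ are defined. The first map is a cell. The second is locally a smooth affine scheme over $\mathcal R/\xi$, of relative dimension $n$, with connected geometric fibres. Over $z=0$ these fibres are affine spaces. Over $z\ne0$, the composite is the projection to $U^\pi$ followed by a cell.*
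3. *In Family II, $U$ is a cell over $T\times\mathbb D$, for a variety $T$ over $\Omega^\sharp$ on which the quotients (3.2) modulo $\xi$ are defined.*

*Proof.* **Step 1: coordinates.** A point of $U$ gives a homomorphism $B_\alpha\to\mathcal R$. If $\epsilon$ is a unit on $Y_\alpha$, some power of $\pi$ times $\epsilon^{\pm1}$ lies in $B_\alpha$. The $\pi$-orders of these two elements are upper semicontinuous and have constant sum. So, locally on $U$, the unit $\epsilon$ is a bounded power of $\pi$ times a unit of $\mathcal R$.

Split $U$ into pieces by fixing the $\pi$-orders of finitely many units. These are $g$, $\partial_uG$, and the unit factors that occur when $\varphi_{j\alpha_j}$ and $\det(\partial x/\partial\eta)$ are written as monomials in $\eta$. On each piece, write $\eta_l=\delta_l\zeta_l$ as follows. If $\eta_l$ cuts out $E_l$, then $\zeta_l$ is a unit and
$$\delta_l=\pi^{k_l(w)+O(1)}\xi^{k_l(v)}.$$
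For the other coordinates, take $\delta_l=1$.

Let $c$ be the $\pi$-order of $\partial_uG$. Every function on $Y_\alpha$ is a polynomial in $\eta,u$ divided by a power of $\pi g$. We can therefore fix $M>2c$, independently of $w$ and $v$, so that the piece consists of the $(\zeta,u)\in\mathcal R^{n+1}$ with $G(\delta\zeta,u)=0$ that satisfy:

- (i) locally closed conditions modulo $\pi^{M-c}$, saying that the orders are the prescribed ones and that the generators of $B_\alpha$ are integral;
- (ii) the invertibility modulo $\xi$ of the $\zeta_l$ attached to divisors, of $g/\pi^{\operatorname{ord}g}$, and of $\partial_uG/\pi^c$.

For large $M$, the quotients (3.2) modulo $\pi$ also depend only on $(\zeta,u)\bmod\pi^{M-c}$. Choose $M_0$ so that $k_i(w)\ge M_0$ implies $\pi^M\mid\delta_i$.

Now take an arc with $k_i(w)\ge M_0$. For $M_0$ large, $E_i$ must meet $Y_\alpha$. Hensel's lemma lets us replace $\eta_i$ by $0$, which gives a point of $E_i$ over $W(k)[1/\pi]$. A smooth irreducible variety with a rational point is geometrically irreducible. This proves (1).

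**Step 2: the spaces $T$ and $\widetilde T$.** Let $T$ consist of the pairs $(\zeta\bmod\pi^M,\ u\bmod\pi^{M-c})$ satisfying (i) and $G\equiv0\bmod\pi^M$. In case (2) it does not depend on $z$, because $\xi$ occurs only in $\delta_i$ and $\pi^M\mid\delta_i$. Let $\widetilde T$ consist of the pairs $(\zeta\bmod\pi^M\xi,\ u\bmod\pi^{M-c}\xi)$ satisfying (i), (ii) and $G\equiv0\bmod\pi^M\xi$.

Given lifts $\zeta^0,u^0$ of a point of $T$, write $\zeta=\zeta^0+\pi^M\zeta'$ and $u=u^0+\pi^{M-c}u'$. The fibre of $\widetilde T$ is the open set given by (ii) in the hypersurface $\pi^{-M}G=0$ over $\mathcal R/\xi$. It is smooth, since the derivative in $u'$ is invertible.

Over $z=0$, this equation is affine linear in $(\zeta',u')$ and (ii) is automatic, so the fibre is an affine space. Over $z\ne0$, the fibre is the product of $\mathbb G_m$ with a dense open subset of $E_i$, so it is connected.

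In Family II, all conditions modulo $\pi$ are void. The space $\widetilde T$ is then the product of $\mathbb D$ with a fixed variety, which we take as the $T$ of (3).

**Step 3: the cell.** By Hensel's lemma, a point of the piece is the same as a point of $\widetilde T$ together with a lift $\zeta\in\mathcal R^n$. Put $\Pi=(\pi\xi)^{L_1}$, with $L_1$ large. Let $U'$ be the space that records the point of $\widetilde T$ and $\zeta\bmod\Pi$. Then $U'\to\widetilde T$ is a cell.

Taylor's formula gives, for a fixed $c'$,
$$x(\zeta+\Pi y)=x(\zeta)+\Pi\,\mathsf Jy+(\pi^{-c'}\Pi)^2Q(y),\qquad y\in\mathcal R^n.$$
Here $Q$ is a convergent power series over $\mathcal R$, the matrix $\pi^{c'}\mathsf J$ is integral, and $\det(\pi^{c'}\mathsf J)$ is a unit times a monomial.

For large $L_1$, the right side equals $x(\zeta)+\Pi\mathsf J\bigl(y+\pi\xi Q_1(y)\bigr)$ with $Q_1$ integral. The map $y\mapsto y+\pi\xi Q_1(y)$ is a bijection of $\mathcal R^n$. Thus the fibres of $U\to U'$ are the cosets $x+\Pi\mathsf J\mathcal R^n$. At a level $L\gg L_1$, the map $U\to U'$ is therefore a torsor under the cokernel of $(\pi\xi)^L(\Pi\mathsf J)^{-1}$, and so it is a cell.

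In Family I over $z\ne0$, the whole construction is the product of its $\pi$-part and its $\xi$-part. This gives the last assertion of (2). ∎

### 3.3 Shifting the strata

Fix a geometrically irreducible $E_i$ and $r\ge1$. Put $v=r\mathbf n_i$ and $N=rN_i$, and take $m'>N$. Inside $\{x\in X(B^+_{\rm dR}):\operatorname{ord}f(x)<m'\}$, consider
$$Z'=\{\operatorname{ord}f\ge N-1\},\qquad V=\{\operatorname{ord}\varphi_{j\beta}\ge v_j\text{ for all }j,\beta\}.$$
Let $V_\alpha\subset V$ be the open set where equality holds for all $\beta=\alpha_j$.

**Lemma 3.4.** *For each non-empty $V_\alpha$, the lowest non-zero group $\mathbb H^\kappa(V_\alpha,\Lambda)$ has degree $2r\nu_i$ and dimension one. There is a linear form $\theta$ on $\mathbb H^{2r\nu_i}(V,\Lambda)$ that is non-zero on each of these groups. If $\theta_{i,r}=0$, then $\theta$ kills the image of $\mathbb H^{2r\nu_i}(Z',\mathcal N_{N-1})$.*

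*Proof.* Define the same sets in Family II. Over $z=0$ they are ordinary cylinders over $\Omega^\sharp$. There the non-empty $V_\alpha$ are dense open subsets of $\mathrm{Cont}_{i,r}$, and the trace on $\mathrm{Cont}_{i,r}$ has the required properties.

Each of $V$ and $Z'$ is filtered by closed subsets with finitely many strata $S_w$, and $\mathcal N_{N-1}$ is an extension of constant sheaves on unions of strata. By Lemmas 3.2 and 3.3(3), the strata and the $V_\alpha$ have constant direct images with compact support on $\mathbb D$. So all groups in the statement are stalks of finite locally constant sheaves on $\mathbb D$, and all maps between them come from maps of sheaves. As $\mathbb D$ is connected, the diagrams of stalks at $z=0$ and $z=1$ are isomorphic. ∎

**Lemma 3.5.** *Let $i\in I$, $v=r\mathbf n_i$ and $N=rN_i$. Suppose that $k_i(w)\ge M_0$ and $1\le m\le w_0$. There is a commutative diagram*
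$$\begin{array}{ccccc}
\mathbb H^{*}(Z_{m+N},\mathcal K_{m+N})&\to&\mathbb H^{*}(F_{w+v},\mathcal K_{m+N})&\leftarrow&\mathbb H^{*}(S_{w+v},\mathcal K_{m+N})\\
\downarrow&&\downarrow&&\downarrow\\
\mathbb H^{*}(Z_m,\mathcal K_m)&\to&\mathbb H^{*}(F_w,\mathcal K_m)&\leftarrow&\mathbb H^{*}(S_w,\mathcal K_m)
\end{array}$$
*whose vertical maps lower degrees by $2r\nu_i$. The right one is an isomorphism. The left one is zero if $\theta_{i,r}=0$.*

*Proof.* Let $\alpha$ be the chart of $w$. In the situation of Lemma 3.3(1), both strata are empty and we take zero maps. So assume we are not in that situation.

**Construction.** The top row lives in finitely many degrees. Choose $m'$ so large that removing $Z_{m'}$ changes nothing in those degrees. We work in Family I, inside the open set $f(x)\notin\xi^{m'}\mathcal R$.

Let $\mathcal Z$ be the closed locus where $\varphi_{j\beta}(x)\in\xi^{v_j}\mathcal R$ for all $j,\beta$, and $f(x)\in\pi^m\xi^N\mathcal R$. On $\mathcal Z$, define $w'(x)$ like $w(x)$, using the $\pi$-orders of the elements $\varphi_{j\beta}(x)/\xi^{v_j}$. Put
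$$\mathcal F=\{w'\ge w\},\qquad\mathcal S=\{w'=w\}\cap U(\alpha,\lfloor w\rfloor,v).$$
Then $\mathcal F$ is closed in $\mathcal Z$, and $\mathcal S$ is open in $\mathcal F$. We equip these spaces with the pull-back of $\mathcal K$ under $f(x)/\pi^m\xi^N\bmod\pi$.

Over $z=0$, the spaces $\mathcal Z$ and $\mathcal F$ are closed subsets of $Z_{m+N}\setminus Z_{m'}$ and $F_{w+v}\setminus Z_{m'}$, and $\mathcal S$ is $S_{w+v}$. Over a point $z\ne0$, the three spaces are
$$Z_m\times V,\qquad F_w\times V,\qquad S_w\times V_\alpha.$$
The complex there is the pull-back of $\mathcal K$ under $(-a)^{-N}f_m$, and we identify it with $\mathcal K_m$. In case (M) we use the scaling invariance of $\mathcal N$. In case (E) we rescale $\pi$ by a constant, which preserves all the strata.

The point $0$ is the limit of the discs around it. So every class in the stalk at $0$ of an étale sheaf on $\mathbb D$ extends to a small disc. By base change, for small $z\ne0$ we get specialization maps from the cohomology of the fibres over $0$ to that of the fibres over $z$. They are compatible with the finitely many maps considered in this proof.

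Define the vertical maps by restricting to the fibre over $0$, specializing, and applying $\mathrm{id}\otimes\theta$. The diagram then commutes.

**The right map.** By Lemma 3.3(2), each piece of $\mathcal S$ is the preimage of $T'\times\mathbb D$ for a closed subscheme $T'\subset T$, and our complex comes from $T'$. Lemma 3.2 and the trace map of $\widetilde T\to T\times\mathbb D$ give a morphism from the direct image of the piece on $\mathbb D$ to a shift of the constant complex $R\Gamma_c(T',\mathcal K)$.

Over $z=0$, this morphism is an isomorphism, since all the fibres are acyclic. Over $z\ne0$, it is $\mathrm{id}\otimes\theta$ followed by an isomorphism, by Lemmas 3.3(2) and 3.4. Specialization in a constant complex is the identity. Hence the right map is an isomorphism.

**The left map.** On the locus $\{f(x)\in\pi^m\xi^{N-1}\mathcal R\}$, consider the map to $\mathcal R/\pi\xi$ given by $f(x)/\pi^m\xi^{N-1}$. Let $\iota:\mathcal R/\pi\to\mathcal R/\pi\xi$ be multiplication by $\xi$, and let $\rho:\mathcal R/\pi\xi\to\mathcal R/\pi$ be reduction. Put $\mathcal B=\iota_*\mathcal K$, and let $\mathcal B'$ be the fibre of the adjunction map
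$$\mathcal B\to\rho^!R\rho_!\mathcal B.$$

Over $z=0$ we have $\rho\iota=0$ and $R\Gamma_c(\mathbb A^1,\mathcal K)=0$. So $\mathcal B'\to\mathcal B$ is an isomorphism there.

Over $z\ne0$, the space $\mathcal R/\pi\xi$ is a product of two affine lines, and $\rho$ is the first projection. Up to scaling the first line, the map $\mathcal B'\to\mathcal B$ is $\mathcal K\boxtimes\mathcal N\to\mathcal K\boxtimes\Lambda_0$.

Pull back this map to our locus. We find that the specialization of any class of $\mathbb H^*(Z_{m+N},\mathcal K_{m+N})$ comes from
$$\mathbb H^*(Z_m,\mathcal K_m)\otimes\mathbb H^*(Z',\mathcal N_{N-1}).$$
If $\theta_{i,r}=0$, it is killed by $\mathrm{id}\otimes\theta$, by Lemma 3.4. ∎

### 3.4 Proof of Proposition 3.1

Call $i$ *bad* if $\nu_i<\sigma N_i$. For bad $i$ with $E_i$ geometrically irreducible, choose $r_i$ with $\theta_{i,r_i}=0$. For the other $i$, put $r_i=1$.

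Let $I_w$ be the image of $\mathbb H^*(S_w,\mathcal K_m)$ in $\mathbb H^*(F_w,\mathcal K_m)$. For $m<w_0$, the complex $\mathcal K_m$ is constant on $F_w$ and independent of $m$. So there are only two versions of $I_w$, for $m=w_0$ and for $m<w_0$. The following applies to both.

By (3.1) and the right-hand isomorphisms of Lemma 3.5, every $\mathbb H^*(S_w,\mathcal K_m)$ is a shift of one of finitely many graded groups. Its dimension is therefore bounded, and it lives in degrees
$$\kappa\ge2\sum_ik_i(w)\nu_i-C.\tag{3.3}$$

The middle map of Lemma 3.5 sends $I_{w+r_i\mathbf n_i}$ onto $I_w$. Sort the vectors $w$ into finitely many classes, according to:

- the error term in (3.1);
- the values of those $k_i(w)$ that are smaller than $M_0$;
- the residues modulo $r_i$ of the other $k_i(w)$.

On each class, $\dim I_w$ is a bounded non-decreasing function on a product of copies of $\mathbb N$. By Dickson's lemma, each superlevel set of this function has finitely many minimal elements. Hence there is $M_1\ge M_0+\max r_i$ such that $I_w\to I_{w-r_i\mathbf n_i}$ is an isomorphism whenever $k_i(w)\ge M_1$.

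Let $0\ne\gamma\in\mathbb H^\kappa(Z_m,\mathcal K_m)$. We may assume that $m>r_iN_i$ for all $i$. Since $\operatorname{codim}Z_{m'}\to\infty$, there is a last $w$, with $w_0\ge m$ and $S_w\neq\emptyset$, such that $\gamma|_{F_w}\ne0$. This restriction lies in $I_w$.

Suppose that $k_i(w)\ge M_1$ for a bad $i$. Then $E_i$ is geometrically irreducible, by Lemma 3.3(1). In Lemma 3.5, the middle map does not kill $\gamma|_{F_w}$, while the left map kills $\gamma$. This is a contradiction.

Thus $k_i(w)$ is bounded for all bad $i$. By (3.3) and (3.1),
$$\kappa\ge2\sigma\sum_ik_i(w)N_i-C'\ge2\sigma m-C''.$$
Finally, $\kappa\le2n(m+1)+1$. By (3.3), only polynomially many $w$ can occur as the last index of a class. Each contributes at most $\dim I_w$ to the dimension. ∎

## 4 Exact bounds at large primes

Let $f\in\mathbb Z[x]$, and fix a positive rational number $\sigma\le\sigma(f)$. Choose an odd prime $\ell$ as in Lemma 2.2, larger than $4n$ times the denominator of $\sigma$.

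Let $p\ne\ell$ be large, and put $k=\overline{\mathbb F}_p$. In particular, we assume that Lemma 2.2 applies, that the resolutions have good reduction, and that $p\nmid N_i$. We also assume that the critical values of $f$ modulo $p$ are the reductions of those of $f$, and that these reductions are distinct.

Let $U\subset\mathbb A^n_k$ be a principal open set. For $m\ge1$, let $f_m$ now denote the coefficient of $t^m$ in $f(x(t))$, on the whole arc space $\mathcal LU$. Let $c_m(U)$ be the least $\kappa$ with $\mathbb H^\kappa(\mathcal LU,\mathcal A(f_m))\ne0$. Rescaling $t$ shows that $f_m$ may be multiplied by any non-zero constant.

**Lemma 4.1.** *We have*
$$\mathbb H^*(\mathcal LU,\mathcal A(f_m))=\bigoplus_b\mathbb H^*(Z_m(f-b),\mathcal A_m),$$
*where $b$ runs over the critical values. Hence $c_m(U)\ge2\sigma m-C_U$.*

*Proof.* Where $f(x(0))$ is not a critical value, $f_m$ is a non-constant affine function of the $m$-th coefficient of $x$. So this locus has no cohomology.

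Now consider a stratum $S_w$ for $f-b$ with $1\le w_0<m$. By Step 3 of Lemma 3.3, with $v=0$, we may replace it by the corresponding set of jets on $Y_\alpha$. Some $k_i(w)$ is positive. The automorphisms $\eta_i\mapsto\eta_i(1+yt^{m-w_0})$, for $y\in\mathbb A^1$, preserve this set. They change $f_m$ by $N_iy$ times the leading coefficient of $f-b$. Integrating over $y$ shows that the cohomology is zero.

This gives the decomposition. An inessential divisor stays inessential over an open set, so the last assertion follows from Proposition 3.1 in case (E). ∎

**Lemma 4.2.** *Let $\mathcal M$ be an open subscheme of affine $n\ell(m+1)$-space over $k[a]$, with an action of $\mu_\ell$ over $k[a]$ and an invariant function $P$. Assume that:*

- *the geometric generic fibre is the $\ell$-th power of the space of $m$-jets of $U$, with the cyclic action, and $P$ is the sum of the $\ell$ copies of $f_m$;*
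- *the fixed locus, together with $P$, is a constant family.*

*Then $\mathbb H^\kappa(\mathcal M_0,\mathcal A(P))\ne0$ for some $\kappa\le\ell c_m(U)$, provided that $c_m(U)$ is finite.*

*Proof.* Let $\mathsf P_0\to\mathsf P_\eta$ be the specialization map on $R\Gamma_c$, in the derived category of $\Lambda[\mu_\ell]$-modules. It is an isomorphism on the fixed loci. The complements carry free actions, so they contribute perfect complexes [SGA4½, Rapport, §4]. Hence the cone is perfect.

Let $j$ be the top degree of the compactly supported cohomology of one factor. Choose a class in degree $j$, and a linear form taking the value $1$ on it. Their external $\ell$-th powers give equivariant maps
$$\Lambda[-\ell j]\to\mathsf P_\eta\to\Lambda[-\ell j]$$
whose composite is the identity. If $\mathsf P_0$ lived in degrees less than $\ell j$, the second map would factor through the cone. The trivial module would then be a direct summand of a perfect complex. This is impossible, because it has infinite projective dimension. ∎

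**Proposition 4.3.** *We have $c_m(U)\ge2\sigma(m+1)$ for all $m\ge1$.*

*Proof.* We apply Lemma 4.2 to $\mathcal M=U(R)$, for two $k[a]$-algebras $R$ with a $\mu_\ell$-action. Each is free of rank $\ell(m+1)$, has invariant ring $k[a][u]/u^{m+1}$, and is generically a $\mu_\ell$-torsor over that ring. We take for $P$ the coefficient of $u^m$ in the trace of $f(x)$. The hypotheses of the lemma then hold.

**A smooth branch.** Take
$$R=k[a][t]/(u^{m+1}),\qquad u=t^\ell-a.$$
At $a=0$ we have $P=\ell f_{\ell m}$. So $c_{\ell m}(U)\le\ell c_m(U)$. Iterating, and using Lemma 4.1, we obtain $c_m(U)\ge2\sigma m$.

This holds for every principal open $U$. Cut by one equation at a time, and use the exact sequence for a closed subset. This gives the same bound for the arcs with a given origin $x_0$.

**A node.** Put $u=a^\ell-t^\ell$ and
$$R=k[a][t,t']\Big/\Bigl(tt'-a^{m+1},\ \ t'^{\,\ell}-\sum_{j=0}^ma^{\ell j}u^{m-j}\Bigr).$$
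Let $\mu_\ell$ act with weight $1$ on $t$ and weight $-1$ on $t'$. The relations imply $u^{m+1}=0$, and for $a\ne0$ the algebra is $k[t]/(u^{m+1})$. The elements $1,t,\dots,t^{\ell m},t',\dots,t'^{\,\ell-1}$ span $R$, so they form a basis. Thus $R$ has the stated properties.

At $a=0$, the algebra is the quotient of $k[t,t']/(tt',t^{\ell m+1},t'^{\,\ell+1})$ by $t'^{\,\ell}=(-1)^mt^{\ell m}$. So, up to an affine bundle, $\mathcal M_0$ is the space of pairs consisting of an $\ell m$-jet $x$ and an $\ell$-jet $x'$ with the same origin. On it,
$$P=\ell\bigl((-1)^mf_{\ell m}(x)+f_\ell(x')\bigr).$$
This space has dimension $n(\ell m+\ell+1)$. Over each origin, the first part and the Künneth formula bound the degree of the compactly supported cohomology by
$$2n(\ell m+\ell+2)-2\sigma\ell(m+1).$$
The base adds at most $2n$. Lemma 4.2 now gives
$$\ell c_m(U)\ge2\sigma\ell(m+1)-4n.$$
Since $c_m(U)$ is an integer, our choice of $\ell$ finishes the proof. ∎

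By Lemma 4.1 and (2.1), for every critical value $b$ we obtain
$$\mathbb H^\kappa(Z_m(f-b),\mathcal A_m)=\mathbb H^\kappa(Z_m(f-b),\mathcal N_m)=0\qquad\text{for }\kappa<2\sigma(m+1).\tag{4.1}$$

**Proposition 4.4.** *Let $f(x,y)$ be the sum of a form $F(x)$ of degree $d>1$ in $n'$ variables and of terms of degree less than $d$ in $x$. Suppose that the origin is the only critical point of $F$. Then $\sigma(f)\ge n'/d$.*

*Proof.* We may assume that $\sigma=\sigma(f)$ is finite. Take $\ell\equiv1\bmod d$, and put $\tau=(\ell-1)/d$. Let $E_i$ be essential with $\nu_i/N_i=\sigma$, and put $m=2N_i-1$. For large $p$, Lemma 2.2, (2.1) and Lemma 4.1 give
$$c_m:=c_m(\mathbb A^n)\le2\sigma(m+1).$$

We use the smooth branch $R$ again, but we allow poles. Let $\mathcal M$ consist of the $x\in(t^{-\tau}R)^{n'}$ and $y\in R^{n-n'}$. Then $f(x,y)$ lies in $t^{-(\ell-1)}R$, whose invariants are still $k[a][u]/u^{m+1}$. So $P$ is defined as before. The generic fibre and the fixed locus are unchanged, and Lemma 4.2 applies.

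At $a=0$, the function $P$ is $\ell$ times the coefficient of $t^{\ell m}$. Suppose that $x$ has a pole of order $j\ge1$, with leading coefficient $x_{-j}$. Then $P$ is affine in the coefficient of $t^{\ell m+j(d-1)}$ in $x$, with linear part $\ell\,\nabla F(x_{-j})\ne0$. This coefficient is a coordinate on $\mathcal M_0$, because $j(d-1)+\tau<\ell$. Hence the locus with poles has no cohomology.

The remaining locus has codimension $n'\tau$, and it computes $c_{\ell m}$. Using Proposition 4.3, we get
$$2\sigma(\ell m+1)+2n'\tau\le c_{\ell m}+2n'\tau\le\ell c_m\le2\sigma\ell(m+1).$$
Therefore $\sigma(\ell-1)\ge n'\tau$, which is the claim. ∎

## 5 Proof of the main theorems

### 5.1 Large residue characteristic

Let $\sigma\le\sigma(f)$. We may assume that $\sigma$ is rational. Let $K$ have large residue characteristic, and let $m_\psi=m+1\ge2$. Denef's formulas [Den91, 1.4.4, 3.3, 3.4] can be written as $E_{f,K,\psi}=\sum_b\psi(b)e_b$, where $b$ runs over the critical values in $K$ and
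$$e_b=\sum_{\mathbf k\in\mathbb N^I,\ \sum k_iN_i\ge m}q^{-n-\sum k_i\nu_i}\sum_{y\in Y_{\mathbf k}(\mathbb F_q)}\overline\psi(f_{\mathbf k}(y)).\tag{5.1}$$
Here $\overline\psi(y)=\psi(\pi^my)$. The variety $Y_{\mathbf k}$ is the $n$-dimensional torus bundle of leading coefficients over the stratum of the resolution given by the support of $\mathbf k$. The function $f_{\mathbf k}$ is the leading coefficient of $f-b$ if $\sum k_iN_i=m$, and is zero otherwise.

Only finitely many pairs $(Y_{\mathbf k},f_{\mathbf k})$ occur. So each inner sum is a signed sum of a bounded number of Frobenius eigenvalues $\lambda$, uniformly in $p$ [Kat01]. They satisfy $1\le|\lambda|\le q^n$ [Del80].

Over $\mathbb F_q((t))$, formula (5.1) computes the trace of Frobenius on $\mathbb H^*(Z_m(f-b),\mathcal A_m)$. Apply it over $\mathbb F_{q^e}((t))$ for all $e$. By (4.1), the result is $O(q^{-e\sigma(m+1)})$, with a constant independent of $e$.

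It follows that the finitely many terms $\lambda q^{-n-\sum k_i\nu_i}$ of modulus greater than $q^{-\sigma(m+1)}$ cancel each other. The remaining terms have $\sum k_i\nu_i\ge\sigma(m+1)-n$. There are $O(j^{n-1})$ vectors $\mathbf k$ with $Y_{\mathbf k}\ne\emptyset$ and $\sum k_i\nu_i=j$. Hence
$$|E_{f,K,\psi}|\le C\sum_{j\ge\sigma(m+1)-n}(j+1)^{n-1}\min\{q^{-j},q^{-\sigma(m+1)}\}\le C'm_\psi^{n-1}q^{-\sigma m_\psi},\tag{5.2}$$
where $j$ runs over non-negative integers and $C'$ is independent of $K$ and $\psi$.

### 5.2 The equality $\sigma(f)=\operatorname{moi}(f)$

By (5.2) we have $\sigma(f)\le\operatorname{moi}(f)$. Suppose that $\sigma(f)<\sigma'<\operatorname{moi}(f)$. Let $E_i$ be an essential divisor for $f-b$ with $\nu_i/N_i=\sigma(f)$. We take fields $K$ over which $b$ and $E_i$ are defined, and form the numbers $\Delta(m)$ for $f-b$.

The number $\Delta(m)$ is the integral over $u\in\mathcal O^\times$ of $\psi(-ub)E_{f,K,\psi(u\,\cdot)}$, where $m_\psi=m+1$. So $\sum\Delta(m)T^m$ converges for $|T|<q^{\sigma'}$ if $p$ is large.

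By Denef's formula, this series is a polynomial of bounded degree divided by $\prod_j(1-q^{-\nu_j}T^{N_j})$. Multiply it by the factors with $\nu_j\ge\sigma'N_j$. The result has no poles, so it is a polynomial of bounded degree. Its coefficients are bounded, because $|\Delta(m)|\le1$. Therefore
$$|\Delta(m)|\le C_m\,q^{-\sigma'(m-C)},$$
with $C$ and $C_m$ independent of $K$.

Choose $m=rN_i-1\ge1$ so large that $\sigma'(m-C)>r\nu_i$, and then choose $p$ large. By Lemma 2.2, Frobenius has the eigenvalue $q^{-r\nu_i}$ on $\mathbb H^{2r\nu_i}(Z_m,\mathcal N_m)$ over $\mathbb F_q((t))$. The groups of lower degree vanish by (4.1), and those of higher degree have smaller eigenvalues. So $\Delta(m)$ is not $o(q^{-er\nu_i})$ over the unramified extensions of degree $e\to\infty$. Since $\Delta(m)$ is the same for $K$ and for $\mathbb F_q((t))$, this is a contradiction.

### 5.3 Proof of the Main Theorem 1.3

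Let $K$ be any $p$-adic field. We may assume that $\Phi$ is the characteristic function of a ball $B=x_0+\pi^j\mathcal O^n$. We may also assume that $f$ has a critical point, since otherwise the integral vanishes for large $m_\psi$.

Put $\tilde f(x,x')=f(x)-f(x')$. Then $E_{\tilde f,K,\psi}=|E_{f,K,\psi}|^2$ for every $K$. By 5.2,
$$\sigma(\tilde f)=\operatorname{moi}(\tilde f)=2\operatorname{moi}(f)\ge2\sigma.$$
Choose $\ell\ne p$ as in Lemma 2.2 for $\tilde f$. Choose $c$ so that the polynomial $\pi^c\tilde f(x_0+\pi^jx,x_0+\pi^jx')$ has coefficients in $\mathcal O$. Over $\overline K$ it differs from $\tilde f$ only by an affine change of variables and a scalar. So Proposition 3.1 applies to it in case (M), with exponent $2\sigma$.

For this polynomial, the trace formula and Deligne's bound give $\Delta(m)=O(m^Cq^{-2\sigma m})$. For large $m_\psi$ it follows that
$$\int_{\mathcal O^\times}|E^\Phi_{f,K,\psi(u\,\cdot)}|^2\,|du|=\operatorname{vol}(B)^2\,\Delta(m_\psi+c-1)=O(m_\psi^Cq^{-2\sigma m_\psi}).\tag{5.3}$$

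Fix a non-trivial character $\psi_0$. By Igusa's expansion ([Igu78], [Den91, §1.4]), for large $|y|$ the integral $E^\Phi_{f,K,\psi_0(y\,\cdot)}$ is a finite linear combination of functions
$$\psi_0(by)\,\chi(\operatorname{ac}y)\,|y|^\lambda(\log|y|)^h.$$
Here $b$ is a critical value, $\chi$ is a character of $\mathcal O^\times$, and $0\le h\le n-1$.

For large $|y|$, the functions attached to distinct pairs $(b,\chi)$ are orthogonal on $y\mathcal O^\times$. So (5.3) forces $\operatorname{Re}\lambda\le-\sigma$ in every term that occurs. This proves (2).

Statement (1) follows from (5.2) for large primes, and from (2) for the finitely many others. ∎

### 5.4 Proof of the Main Theorem 1.4

Put $n'=n-s$. By Bertini's theorem, the restriction of $f_d$ to a general rational subspace of dimension $n'$ has no critical point other than the origin. After a change of variables in $\mathrm{GL}_n(\mathbb Z)$, depending only on $f_d$, the polynomial $f$ has the shape of Proposition 4.4. With 5.2, this gives $\operatorname{moi}(f)\ge n'/d$.

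Fixing the last $s$ variables, it suffices to bound $E_{F_y}(N,\omega)$ uniformly in $y$, where
$$F_y(x)=F(x)+\sum_{|\gamma|<d}y_\gamma x^\gamma,\qquad y\in\mathbb Z^D.$$
For $h\ge1$, consider the polynomial
$$H(x_1,\dots,x_{2h},y)=\sum_{j=1}^{2h}(-1)^jF_y(x_j).$$
It satisfies
$$E_H(N,\omega)=N^{-D}\sum_{y\bmod N}|E_{F_y}(N,\omega)|^{2h}.$$

By Proposition 4.4 and 5.2, we have $\operatorname{moi}(H)\ge2hn'/d$. So the Main Theorem 1.3 gives
$$E_H(p^m,\omega)\le Cm^Cp^{-2hn'm/d}$$
for all $p$ and all $m\ge2$. The same bound holds for $m=1$. Indeed, $|E_{F_y}(p,\omega)|\le(d-1)^{n'}p^{-n'/2}$ for all $y$ and almost all $p$, by [Del74, Théorème 8.4].

The Chinese remainder theorem and the divisor bound now give $E_H(N,\omega)\le C'N^{1-2hn'/d}$, where $C'$ depends only on $F$ and $h$. Hence, for every $y$,
$$|E_{F_y}(N,\omega)|\le C'^{\,1/2h}\,N^{-n'/d+(D+1)/2h}.$$
Taking $h>(D+1)/2\varepsilon$ completes the proof. ∎
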